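\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Stability and instability in two degrees of freedom]{Analytic instability and optimal stability conditions in two degrees of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\omega\in\R^2\setminus\{0\}$ we give explicit real analytic, Kolmogorov non-degenerate Hamiltonians with two degrees of freedom that have a Lyapunov unstable invariant torus with rotation vector $\omega$. For Diophantine $\omega$ we determine which Birkhoff normal forms allow a torus, or an indefinite elliptic equilibrium, of a smooth Hamiltonian to be unstable. They are exactly those whose isoenergetic determinant vanishes identically.

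Equilibria turn out to be more rigid than tori. In a Denjoy--Carleman class, all non-degenerate Diophantine elliptic equilibria are Lyapunov stable if and only if the class is quasi-analytic.
\end{abstract}

\maketitle

\section{Introduction}

An elliptic equilibrium or a quasi-periodic invariant torus is called \emph{KAM stable} when the invariant Lagrangian tori around it have Lebesgue density one there. Kolmogorov's non-degeneracy condition guarantees this, and for analytic Diophantine systems so does the much weaker condition of R\"ussmann \cite{Bou,EFK1,EFK2}. With two degrees of freedom an invariant torus separates its energy level, and Arnold \cite{Arn} obtained Lyapunov stability under the isoenergetic non-degeneracy condition. A twist of any finite order on the energy level of the equilibrium is in fact enough \cite{CM}. Trujillo \cite{Tru} showed that KAM stability is not enough. He built Kolmogorov non-degenerate Gevrey Hamiltonians with two degrees of freedom having an unstable torus with any rotation vector $\omega$, or an unstable elliptic equilibrium with any frequency vector such that $\omega_1\omega_2<0$.

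His perturbations are made of bump functions, and his integrable Hamiltonians have straight level curves. Two questions arise. How much regularity is compatible with instability? And what is the optimal replacement for Arnold's condition? The second was asked by Fayad and Krikorian \cite[Question 21]{FK2}. As for the first, analytic examples with Diophantine frequencies are due to Farr\'e and Fayad \cite{FF} for tori in at least three degrees of freedom, and to Fayad \cite{Fay} for equilibria in at least four; see \cite{FPSS} for density results in at least five. In two degrees of freedom, Herman's last geometric theorem \cite{FK1} makes a Diophantine torus or equilibrium stable \emph{within its own energy level}. The whole problem therefore lies in the neighbouring levels.

In this work we answer both questions for Diophantine frequencies. We first show that for tori analyticity is no obstacle, whatever the frequency (Section \ref{sec:tori}). For example, if $\omega_2\neq0$ and
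\[
H(\theta,R)=\frac{\omega\cdot R}{1-(1+\epsilon V(\theta))R_1},\qquad V(\theta)=\frac1{3-\cos\theta_1-\cos\theta_2},
\]
then for all but countably many $\epsilon\in(-1,1)$ the torus $R=0$ is accumulated by open sets of escaping orbits. Next we prove that straight level curves are necessary. In the smooth category, Arnold's conclusion holds as soon as the isoenergetic determinant of the Birkhoff normal form has one non-zero Taylor coefficient, and this condition cannot be weakened (Section \ref{sec:twist}). Finally, for equilibria with a non-degenerate normal form, instability can occur in a Denjoy--Carleman class exactly when the class is not quasi-analytic (Section \ref{sec:points}).

The drift along straight resonant lines is the mechanism of \cite{Tru}. The use of a conserved quantity as a parameter that sweeps through resonances comes from \cite{EFK2,Fay,FF}. There it is an additional action, and here it is the energy. The alternative at the start of Section \ref{sec:twist} follows Herman's argument \cite{FK1}, and the iteration of Section \ref{sec:points} is modelled on Moser's treatment of commuting circle maps \cite{Mo2}. Our stability theorems do not cover Liouville frequencies, and in the quasi-analytic case we do not treat degenerate normal forms.

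\section{Setting and notations}

\subsection{Equilibria and invariant tori}
On $\R^4$ Hamilton's equations are $\dot x_j=\partial_{y_j}H$, $\dot y_j=-\partial_{x_j}H$, and we set $x_j-iy_j=\sqrt{2I_j}\,e^{i\theta_j}$. The origin is an \emph{elliptic equilibrium with frequency} $\omega$ if $H=\omega\cdot I+O(|(x,y)|^3)$. On $\T^2\times\R^2$, where $\T=\R/2\pi\Z$, the equations are $\dot\theta=\partial_RH$, $\dot R=-\partial_\theta H$. The torus $\T_0=\T^2\times\{0\}$ has \emph{rotation vector} $\omega$ if $H=\omega\cdot R+O(|R|^2)$. Where $I_1I_2\ne0$ we identify the two settings by $R=I$.

The origin, or $\T_0$, is \emph{Lyapunov stable} if each of its neighbourhoods contains the orbits of all points close enough to it. Since $H$ can be replaced by $-H$ in all our stability statements, we only consider forward orbits. The vector $\omega$ is \emph{Diophantine} if it belongs to one of the sets
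\[
\mathcal D_{\gamma,\tau}=\{\xi\in\R^2 : |k\cdot\xi|\geq\gamma|k|^{-\tau}\text{ for all }k\in\Z^2\setminus\{0\}\},\qquad\gamma,\tau>0.
\]

If $H$ is defined implicitly by $F(\,\cdot\,,H)=0$, where $F=F(\,\cdot\,,E)$ and $\partial_EF\neq0$, then the Hamiltonian vector fields satisfy
\begin{equation}\label{eq:time}
X_H=-(\partial_EF)^{-1}X_{F(\cdot,E)}\qquad\text{on }\{H=E\}.
\end{equation}
In particular, suppose a level is written as $R_2=-P(\theta_1,\theta_2,R_1,E)$. Then its orbits, parametrized by $\theta_2$, are those of the time-periodic Hamiltonian $P$ in the variables $(\theta_1,R_1)$.

\subsection{Birkhoff normal forms}
Smooth means $C^\infty$, and a function is \emph{flat} on a set if it vanishes there with all its derivatives. When $\omega$ is Diophantine, Birkhoff's procedure and Borel's lemma give smooth symplectic coordinates in which
\begin{equation}\label{eq:bnf}
H=B(R)+r,
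\end{equation}
with $B$ smooth and $r$ flat on $\T_0$, or at the origin. The Taylor series of $B$ is the \emph{Birkhoff normal form}, and we also denote it by $B$. It is \emph{Kolmogorov non-degenerate} if $\det\partial^2B(0)\neq0$. For a torus $\partial^2B(0)$ is the mean of $\partial_R^2H$ over $\T_0$, and this defines the condition for every $\omega$. We call $B$ \emph{non-degenerate} if it is not a series in $\omega\cdot R$ alone. This is R\"ussmann's condition, and it follows from Kolmogorov's.

The \emph{isoenergetic determinant} of $B$ is the formal series
\[
\Delta_B=\det\begin{pmatrix}\partial^2B&\nabla B^T\\ \nabla B&0\end{pmatrix}.
\]
Arnold's condition is $\Delta_B(0)\neq0$. We say that $B$ is \emph{ruled} if $\Delta_B$ is the zero series. Assume $\omega_2\ne0$ and define $p(y,E)$ by $B(y,-p)=E$. Then $\Delta_B(y,-p)=-(\partial_2B)^3\partial_y^2p$. So $B$ is ruled if and only if $p$ is affine in $y$, that is, if and only if
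\begin{equation}\label{eq:ruled}
v(B)\cdot R=B
\end{equation}
for some formal curve $v(E)$ in $\R^2$ with $v(0)=\omega$. In that case
\[
B=\omega\cdot R+(\omega\cdot R)(v'(0)\cdot R)+O(|R|^3).
\]
A ruled $B$ is non-degenerate when the direction of $v$ is not constant, and Kolmogorov non-degenerate when $v'(0)$ is not collinear with $\omega$.

\subsection{Function spaces}
A sequence $M=(M_n)_{n\geq0}$ of positive numbers is \emph{admissible} if $M_0=1$, the sequence $M_n/n!$ is logarithmically convex, and $\sup_{n\ge1}(M_{n+1}/M_n)^{1/n}<\infty$. The \emph{Denjoy--Carleman class} $C\{M\}$ consists of the smooth functions that satisfy locally $|\partial^\beta f|\leq C\rho^{|\beta|}M_{|\beta|}$ for some $C,\rho$. The class is \emph{quasi-analytic} if $\sum M_n/M_{n+1}=\infty$. For instance, $M_n=n!\,(\log(n+e))^{\sigma n}$ with $\sigma\ge0$ gives a quasi-analytic class exactly when $\sigma\leq1$. The Gevrey classes $M_n=n!^{1+\sigma}$, $\sigma>0$, are not quasi-analytic.

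We write $O(E^\infty)$ for a function all of whose derivatives, in all variables, are uniformly $O(|E|^N)$ for every $N$.

\section{Analytic instability in action-angle coordinates}\label{sec:tori}

Throughout this section $V:\T^2\to[-1,1]$ is an analytic function whose Fourier coefficients satisfy $\hat V(k)\neq0$ for all $k\neq0$. The function $(3-\cos\theta_1-\cos\theta_2)^{-1}$ is an example, as its expansion in a geometric series shows. We prove two theorems.

\begin{thm}\label{thm:torus}
Let $\omega\in\R^2\setminus\{0\}$ and $N\geq2$. Let $v$ be an analytic curve of non-constant direction with $v(0)=\omega$, and let $h(R)$ solve $v(h)\cdot R=h$, $h(0)=0$. For every $\epsilon\neq0$ the equation
\begin{equation}\label{eq:implicit}
v(H)\cdot R-H+\epsilon H^NV(\theta)=0,\qquad H|_{\T_0}=0,
\end{equation}
defines an analytic Hamiltonian $H=h(R)+O(\epsilon|R|^N)$ for which $\T_0$ is a Lyapunov unstable torus with rotation vector $\omega$. If $v'(0)$ is not collinear with $\omega$, then $H$ is Kolmogorov non-degenerate.
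\end{thm}

\begin{thm}\label{thm:open}
Let $\omega_2\neq0$. For all $\epsilon\in(-1,1)$ outside a countable set, the Kolmogorov non-degenerate Hamiltonian
\[
H(\theta,R)=\frac{\omega\cdot R}{1-(1+\epsilon V(\theta))R_1}
\]
has the following property. Every neighbourhood of $\T_0$ contains a non-empty open set of points whose orbits leave $\{|R|<1/4\}$.
\end{thm}

\begin{remark}
Suppose $\omega$ is Diophantine and $\hat V(0)=0$. Then the Birkhoff normal form in Theorem \ref{thm:torus} is the convergent series $h$. Indeed, the equation $H(\theta,J+\partial_\theta S)=h(J)$ reduces to $v(h)\cdot\partial_\theta S=-\epsilon h^NV$, which has a formal solution.
\end{remark}

\subsection{The energy as a parameter}
A Hamiltonian that is affine in $R$ generates a skew product over a flow on $\T^2$, and has no twist that could stop a resonant drift. By \eqref{eq:time}, it is enough for $H$ to be of this kind on each energy level separately. The flow on $\T^2$ may then depend on the energy and cross all the resonances near $\omega$. No cut-off is needed to keep these resonances apart.

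\subsection{Proof of Theorem \ref{thm:torus}}
Let $F(\theta,R,E)=v(E)\cdot R-E+\epsilon E^NV(\theta)$. At $(R,E)=(0,0)$ we have $F=0$ and $\partial_EF=-1$. The implicit function theorem gives $\delta>0$ and an analytic $H$ on $\{|R|\leq\delta\}$, with $\partial_EF<0$ along its graph and $H-h=O(\epsilon|R|^N)$. The mean of the quadratic part of $H$ is $(\omega\cdot R)\,((v'(0)+\kappa\omega)\cdot R)$ for some constant $\kappa$. This form is non-degenerate if $v'(0)$ is not collinear with $\omega$.

By \eqref{eq:time}, the orbits of $H$ on the level $E$ are, up to a change of time, the solutions of
\[
\theta'=v(E),\qquad R'=-\epsilon E^N\nabla V(\theta)
\]
contained in $\{F(\cdot,E)=0\}$. There are arbitrarily small $E\neq0$ such that $k\cdot v(E)=0$ for some $k\in\Z^2\setminus\{0\}$. For such an $E$ the linear flow $\theta+tv(E)$ has a period $T$. The function
\[
\bar V(\theta)=\frac1T\int_0^TV(\theta+tv(E))\,dt
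\]
has $k$-th Fourier coefficient $\hat V(k)\neq0$, so there is $\theta_0$ with $\nabla\bar V(\theta_0)\neq0$. Choose $R_0$ collinear with $v(E)$ and such that $F(\theta_0,R_0,E)=0$. Then $|R_0|=O(|E|)$, and the solution starting at $(\theta_0,R_0)$ satisfies
\[
R(jT)=R_0-jT\epsilon E^N\nabla\bar V(\theta_0),\qquad j\geq0.
\]
Hence it reaches $|R|=\delta$. \qed

\subsection{Proof of Theorem \ref{thm:open}}
The mean of the quadratic part of $H$ is $(1+\epsilon\hat V(0))(\omega\cdot R)R_1$, which is non-degenerate. After multiplying $H$ by a constant we may assume $\omega=(\alpha,1)$. Reversing time does not affect the conclusion. Write $(x,t,y)=(\theta_1,\theta_2,R_1)$. The level $E$ is
\[
R_2+\big(\alpha+E(1+\epsilon V)\big)R_1=E,
\]
and on it
\begin{equation}\label{eq:circle}
\frac{dx}{dt}=\alpha+E(1+\epsilon V(x,t)),\qquad\frac{dy}{dt}=-E\epsilon\,\partial_xV(x,t)\,y.
\end{equation}
Thus $y(t)\,\partial x(t)/\partial x(0)$ is constant along solutions.

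Fix a reduced fraction $p/q\neq\alpha$. Let $G(x,E,\epsilon)=x(2\pi q)-x-2\pi p$, where $x(t)$ solves the first equation with $x(0)=x$. Since $1+\epsilon V>0$, we have $\partial_EG>0$, and $G\to\pm\infty$ as $E\to\pm\infty$. So $G=0$ defines an analytic function $E=\mathcal E(x,\epsilon)$ on $\T\times(-1,1)$. Integrating \eqref{eq:circle} gives
\[
|\mathcal E|\leq\frac{|p/q-\alpha|}{1-|\epsilon|},\qquad
\partial_\epsilon\mathcal E(x,0)=-\Big(\frac pq-\alpha\Big)\sum_{j\in\Z}\hat V(jq,-jp)e^{ijqx}.
\]
The last function is not constant. Hence $\mathcal E(\cdot,\epsilon)$ is non-constant for all $\epsilon$ outside a discrete subset of $(-1,1)$. We exclude the union of these subsets over all $p/q$.

For the remaining $\epsilon$, take a regular value $E$ in the range of $\mathcal E(\cdot,\epsilon)$. The zeros of $G(\cdot,E,\epsilon)$ are simple. So the first equation in \eqref{eq:circle} has a hyperbolic attracting periodic solution, which persists for nearby energies. In its basin $\partial x(t)/\partial x(0)\to0$, and therefore $|y(t)|\to\infty$ if $y(0)\neq0$. In the coordinates $(\theta,y,E)$ this describes an open set of escaping orbits. Since $|R|=O(|y|+|E|)$, it meets any given neighbourhood of $\T_0$ once $p/q$ is close enough to $\alpha$. \qed

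\section{Stability without isoenergetic non-degeneracy}\label{sec:twist}

All the examples above have ruled normal forms when $\omega$ is Diophantine. We now show that this is forced.

\begin{thm}\label{thm:twist}
Let $\omega$ be Diophantine and let $B=\omega\cdot R+O(|R|^2)$ be a formal series.
\begin{enumerate}
\item If $B$ is not ruled, every invariant torus and every elliptic equilibrium of a smooth Hamiltonian with Birkhoff normal form $B$ is Lyapunov stable.
\item If $B$ is ruled, it is the Birkhoff normal form of a Lyapunov unstable torus of a smooth Hamiltonian. If moreover $\omega_1\omega_2<0$, it is also that of a Lyapunov unstable elliptic equilibrium.
\end{enumerate}
\end{thm}

\begin{remark}
The series $(\omega\cdot R)(1+R_1)$ and $(\omega\cdot R)/(1-R_1)$ agree to second order, and neither has any twist on the zero level. The first forces stability and the second does not.
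\end{remark}

The idea of the proof is as follows. Either the zero level contains tori with different frequency ratios, and these persist on nearby levels, or it is smoothly integrable. In the second case we can average to all orders in the energy on a domain of fixed size. Any twist of finite order in $E$ then dominates the remainder.

\subsection{Proof of Theorem \ref{thm:twist}}\label{sub:screen}
Let $H$ be as in \eqref{eq:bnf} near $\T_0$. Its levels are graphs over $(\theta,R_1)$. We say that $H$ is \emph{screened} if for every small $\delta>0$ there are $\delta'\in(0,\delta)$ and $\eta>0$ with the following property. Each level $\{H=E\}$ with $|E|\leq\eta$ contains a compact invariant set that lies in $\{\delta'<R_1<\delta\}$ and separates $\{R_1\leq\delta'\}$ from $\{R_1\geq\delta\}$ in that level. Let $L$ be the half-line $\{\omega\cdot R=0,\ R_1>0\}$.

\begin{prop}\label{prop:normal}
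Let $\omega$ be Diophantine and suppose that $H$ is not screened. Then there are $\delta>0$, a smooth function $b(R)$ with the same Taylor series as $B$, and a smooth symplectic change of coordinates $\Phi$ such that:
\begin{enumerate}
\item $\Phi-\id$ is flat on $\T_0$ and vanishes outside any prescribed cone around $L$;
\item $H\circ\Phi-b$ is flat on $\{b=0,\ 0\leq R_1\leq\delta\}$;
\item the function $p$ defined by $b(y,-p(y,E))=E$ satisfies $\partial_y^2p=O(E^\infty)$ for $0\leq y\leq\delta$.
\end{enumerate}
In particular $B$ is ruled.
\end{prop}

We first deduce the stability statement.

\begin{proof}[Proof of Theorem \ref{thm:twist}(1)]
In the case of a torus, the proposition shows that both $H(\theta,R)$ and $H(-\theta,-R)$ are screened. Orbits starting near $\T_0$ thus keep $|R_1|<\delta$, and $R_2=O(|R_1|+|E|)$ along them.

An equilibrium with $\omega_1\omega_2>0$ is a strict extremum of $H$, hence stable. If $\omega_1\omega_2<0$, then $L$ lies in the open quadrant $\{R_1,R_2>0\}$. Let $\chi(R)$ be homogeneous of degree zero, smooth away from $0$, equal to $1$ on a cone around $L$, and supported in a slightly larger cone inside the quadrant. With $B$ and $r$ as in \eqref{eq:bnf}, the function
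\[
H^\flat=B(R)+\chi(R)\,r
\]
is a smooth Hamiltonian near $\T_0$, because $r$ is flat. If $\delta$ is small and $|E|$ is small compared with $\delta'$, the levels $E$ of $H$ and $H^\flat$ coincide over $\delta'\leq R_1\leq\delta$ and lie where $\chi=1$. So, if $H^\flat$ is screened, orbits of $H$ starting near the origin keep $I_1<\delta$ and $I_2=O(I_1+|E|)$, and the equilibrium is stable. By the proposition this is the case when $B$ is not ruled.
\end{proof}

The instability statement is obtained with Trujillo's construction \cite{Tru}. We give it in the form needed here and in Section \ref{sec:points}.

\begin{lem}\label{lem:bump}
Let $v$ be a smooth curve with $v(0)=\omega$, $\omega_2\ne0$, whose direction is rational at arbitrarily small positive $E$. Let $h$ solve $v(h)\cdot R=h$, $h(0)=0$. Then some flat perturbation of $h$ makes $\T_0$ unstable. If $\omega_1\omega_2<0$, some flat perturbation of $h(I)$ makes the origin unstable. If $C\{M\}$ is not quasi-analytic, the perturbations can be taken in $C\{M\}$.
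\end{lem}

\begin{proof}
Fix a small $\delta>0$. For large $n$ choose energies $E_n\downarrow0$ and vectors $k_n\in\Z^2\setminus\{0\}$ with $k_n\cdot v(E_n)=0$. Let $\Gamma_n$ be the straight segment $\{h=E_n,\ 1/n\leq R_1\leq\delta\}$, which is parallel to $k_n$. If $\omega_1\omega_2<0$, we take $E_n$ so small that $\Gamma_n$ lies in the open quadrant.

Take cut-off functions $\chi_n$ on the phase space, equal to $1$ near $\{R\in\Gamma_n\}$. We choose their supports compact, pairwise disjoint and disjoint from $\{h=0\}$. For an equilibrium we also require them to lie in $\{I_1I_2\neq0\}$. Put
\[
H=h+\sum_n\epsilon_n\chi_n\sin(k_n\cdot\theta).
\]
If $\epsilon_n>0$ decreases fast enough, the series converges in $C^\infty$ to a function that is flat on $\{h=0\}$. Over $\Gamma_n$ we have $\dot R=-\epsilon_nk_n\cos(k_n\cdot\theta)$ and $k_n\cdot\dot\theta=0$. For a suitable initial phase, $R$ therefore travels along $\Gamma_n$ from $R_1=1/n$ to $R_1=\delta$.

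If $C\{M\}$ is not quasi-analytic, take $\chi_n$ from Proposition \ref{prop:DC}(3) with $\rho=1/2$. The function $\sin(k_n\cdot\theta)$ is analytic near the support of $\chi_n$, so it obeys bounds of the same kind there. Leibniz's rule and the inequality $\binom mjM_jM_{m-j}\leq M_m$ give $|\partial^\beta(\chi_n\sin(k_n\cdot\theta))|\leq C_nM_{|\beta|}$. It remains to impose $\sum\epsilon_nC_n<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twist}(2)]
Realize the formal curve in \eqref{eq:ruled} by a smooth curve $v$. After adding a flat term if necessary, the direction of $v$ is not constant on any interval $(0,\eta)$. Now apply Lemma \ref{lem:bump}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:normal}}
We proceed in three lemmas, assuming throughout that $H$ is not screened. Let $\alpha=\omega_1/\omega_2$.

\begin{lem}\label{lem:zero}
For some $y_0>0$ the zero level contains a smooth family of invariant tori
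\[
R=c(y)+dS_y(\theta),\qquad0\leq y\leq y_0,
\]
with $c_1(y)=y$, $c(0)=0$ and $S_0=0$. The flows on them are conjugate, smoothly in $y$, to linear flows with frequencies close to $\omega$ and collinear with it.
\end{lem}

\begin{proof}
Let $(\alpha,1)\in\mathcal D_{2\gamma,\tau_0}$, put $\tau=\tau_0+3$, and let $A=\{a:(a,1)\in\mathcal D_{\gamma,\tau}\}$. An interval of the form $\{a:|k_1a+k_2|<\gamma|k|^{-\tau}\}$ can meet $[\alpha-x,\alpha+x]$ only if $|k|\geq cx^{-1/(\tau_0+1)}$. Summing their lengths shows that $[\alpha-x,\alpha+x]\setminus A$ has measure $o(x)$. Hence $A$ accumulates on $\alpha$ from both sides.

Apply Theorem \ref{thm:herman} to the family $H(\theta,c+R)$, with constants $\gamma|\omega_2|/2$ and $\tau$. We get smooth families of vectors $\xi(c)$ and of tori $\mathcal T_c=\{R=c+dS_c(\theta)\}$. The torus $\mathcal T_c$ is invariant, with frequency $\xi(c)$, whenever $\rho=\xi_1/\xi_2$ belongs to $A$. Let
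\[
e(c)=\frac1{4\pi^2}\int_{\T^2} H(\theta,c+dS_c(\theta))\,d\theta=\omega\cdot c+O(|c|^2).
\]
When $\rho\in A$, the torus $\mathcal T_c$ lies in the level $e(c)$. We use $(y,E)=(c_1,e(c))$ as coordinates for $c$, so that $\rho(0,0)=\alpha$. It suffices to show that $\rho(y,0)=\alpha$ for all small $y>0$.

Suppose that $\rho(y_1,0)\neq\alpha$ for arbitrarily small $y_1>0$. Choose $a\in A$ strictly between $\alpha$ and $\rho(y_1,0)$. For every small $E$ there is $y_E\in(0,y_1)$ with $\rho(y_E,E)=a$. This gives an invariant graph in the level $E$, on which $R_1=O(y_1+|E|)$.

Any limit of these graphs as $E\to0$ is an invariant torus in the zero level with frequency ratio $a\neq\alpha$. It is therefore disjoint from $\T_0$, which is the set $\{R_1=0\}$ in that level. The mean of $R_1$ on it is non-negative, so $R_1>0$ on it. By compactness, the graphs lie in $\{R_1>\delta'\}$ for some $\delta'>0$ and all small $E$. Thus $H$ is screened, a contradiction.
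\end{proof}

\begin{lem}\label{lem:HJ}
There are $b$ and $\Phi$ satisfying (1) and (2) of Proposition \ref{prop:normal}, such that $b$ has the same Taylor series as $B$.
\end{lem}

\begin{proof}
For $0\leq y\leq y_0$ we look for $p(y,E)$ and $\Sigma(\theta,y,E)$, of zero mean in $\theta$, such that
\begin{equation}\label{eq:HJ}
H\big(\theta,(y,-p)+\partial_\theta\Sigma\big)=E+O(E^\infty).
\end{equation}
Expand $p=\sum p_jE^j$ and $\Sigma=\sum\Sigma_jE^j$. Lemma \ref{lem:zero} provides $p_0$ and $\Sigma_0$. Let $Z_y=\partial_RH(\theta,c(y)+dS_y)$ be the vector field on the corresponding torus. For $j\geq1$ the equation at order $E^j$ is
\[
Z_y\cdot\partial_\theta\Sigma_j-p_j\,(Z_y)_2=\text{a known smooth function of }(\theta,y).
\]
The mean of $(Z_y)_2$ for the invariant measure of $Z_y$ is close to $\omega_2\neq0$, so averaging determines $p_j(y)$. Since $Z_y$ is conjugate to a Diophantine linear flow, smoothly in $y$, we can then solve for $\Sigma_j$. Borel's lemma gives smooth $p$ and $\Sigma$ satisfying \eqref{eq:HJ}.

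As an equation for formal series in $(y,E)$ without constant terms, \eqref{eq:HJ} has a unique solution. Indeed, at each order it is an equation of the above form with $Z_y$ replaced by $\omega$. By \eqref{eq:bnf} this solution is $\Sigma=0$, $p=p_B$, where $B(y,-p_B)=E$. So $\Sigma$ and $p-p_B$ are flat at $(y,E)=(0,0)$.

Multiply $\Sigma$ and $p-p_B$ by a function of $E/y$ that equals $1$ near $0$ and has small support, and extend them by zero to $y\leq0$. They remain smooth, and \eqref{eq:HJ} still holds for $y\geq0$. The map $(y,E)\mapsto J=(y,-p(y,E))$ is a local diffeomorphism. Put $b(J)=E$ and $S(\theta,J)=\Sigma(\theta,y,E)$. The symplectic map $\Phi$ with generating function $\theta\cdot J+S(\theta,J)$ has the required properties.
\end{proof}

\begin{lem}
Property (3) of Proposition \ref{prop:normal} holds for some $\delta>0$.
\end{lem}

\begin{proof}
Suppose not, and fix any small $\delta$. Let $m$ be the least integer such that $w=\frac1{m!}\partial_E^m\partial_y^2p(\cdot,0)$ is not identically zero on $(0,\delta)$. Choose a compact interval $Y\subset(0,\delta)$ on which $w\neq0$. Near $Y$ we have $\partial_y^2p=E^m(w(y)+O(E))$. By (2), the return map of $H\circ\Phi$ to $\{\theta_2=0\}$ in the level $E$ is an exact symplectic map
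\[
f_E(x,y)=(x+2\pi\partial_yp(y,E),\,y)+O(E^\infty).
\]

For $E\ne0$ let $n=\lfloor|E|^{-m}\rfloor$. The first $n$ iterates of the unperturbed map have bounded derivatives of every order in $(x,y)$. Therefore
\[
f_E^n(x,y)=(x+\beta_E\pm2\pi W(y),\,y)+o(1)\qquad\text{as }E\to0
\]
in the $C^\infty$ topology, where $W'=w$ and $\beta_E\in\R$. By Theorem \ref{thm:moser}, $f^n_E$ has an invariant graph $\Gamma\subset\T\times Y$ on which it is minimal. The curve $f_E(\Gamma)$ is also invariant under $f_E^n$, and it meets $\Gamma$ by exactness. Hence $f_E(\Gamma)=\Gamma$.

The orbits through $\Gamma$ form a separating torus in the level $E$. In the level $E=0$ all tori $\{J=\text{const}\}$ over $Y$ are invariant. Since $\delta$ is arbitrary and $\Phi-\id$ is flat on $\T_0$, we conclude that $H$ is screened. This contradiction ends the proof of the lemma and of Proposition \ref{prop:normal}.
\end{proof}

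\section{The regularity threshold for elliptic equilibria}\label{sec:points}

Theorem \ref{thm:torus} gives unstable tori in every class $C\{M\}$. Equilibria behave differently.

\begin{thm}\label{thm:point}
Let $\omega$ be Diophantine with $\omega_1\omega_2<0$, and let $M$ be admissible.
\begin{enumerate}
\item If $C\{M\}$ is quasi-analytic, every elliptic equilibrium with frequency $\omega$ and non-degenerate Birkhoff normal form of a Hamiltonian in $C\{M\}$ is Lyapunov stable.
\item Otherwise, $C\{M\}$ contains a Hamiltonian with a Kolmogorov non-degenerate, Lyapunov unstable elliptic equilibrium of frequency $\omega$.
\end{enumerate}
\end{thm}

\begin{remark}
For analytic Hamiltonians a degenerate normal form implies integrability, by R\"ussmann's theorem \cite{Rus}.
\end{remark}

Part (2) is Lemma \ref{lem:bump} applied to $h=(\omega\cdot I)/(1-I_1)$. For part (1), the difference with the case of tori is that each small non-zero level contains a closed orbit, at which the twist can be measured by finitely many derivatives. If the normal form is ruled, quasi-analyticity makes this twist vanish at all energies. Now a resonant term must vanish on the closed orbit, so it cannot be affine in the action as in Section \ref{sec:tori}. It would create a twist at nearby energies. Hence there are no resonant terms, and all resonant levels are periodic. A Newton scheme then confines the orbits on all levels.

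\subsection{Proof of Theorem \ref{thm:point}}\label{sub:reduction}
Let $H\in C\{M\}$ be as in (1), with $\omega_1>0>\omega_2$. If the Hamiltonian $H^\flat$ of Section \ref{sub:screen} is screened, we have seen that the origin is stable.

Otherwise, apply Proposition \ref{prop:normal} to $H^\flat$, with a cone on which $H^\flat=H$. By property (1), $\Phi$ is also a smooth symplectic map of $\R^4$ near $0$. We obtain smooth coordinates, tangent at $0$ to the original ones, in which $H=b(I)+r$ with $r$ flat on the set $\{b(I)=0\}$. The actions are constant on the zero level. We treat the levels $E>0$; negative energies are handled in the same way after exchanging the two planes.

The distance from a point to $\{b(I)=0\}$ is $O(|b(I)|^{1/2})$. So on the level $E$ all derivatives of $r$ are smaller than any power of $E$. On that level we also have $I_1\geq cE$, so the polar coordinates $(\theta_1,I_1)$ cost only powers of $1/E$. Put $z=x_2-iy_2$. By property (3), on a fixed disc $|z|\leq\delta_0$ the level is
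\[
I_1=c(E)-a(E)I_2+O(E^\infty),
\]
with smooth functions $a$ and $c$. Its return map to $\{\theta_1=0\}$ is therefore
\begin{equation}\label{eq:return}
f_E(z)=e^{2\pi ia(E)}z+O(E^\infty),\qquad a(0)=\alpha:=\omega_2/\omega_1.
\end{equation}

This map has a fixed point $z_E=O(E^\infty)$. Changing $a$ by $O(E^\infty)$, we may assume that the eigenvalues at $z_E$ are exactly $e^{\pm2\pi ia(E)}$. Since $B$ is ruled and non-degenerate, $a(E)-\alpha$ has a zero of finite order at $E=0$. In particular $a'(E)\neq0$ for small $E>0$.

\begin{prop}\label{prop:periodic}
Let $E>0$ be small, with $a(E)=p/q$. Let $W\ni z_E$ be a connected open set such that $f_E^j(W)\subset\{|z|<\delta_0\}$ for $0\leq j<q$. Then $f_E^q=\id$ on $W$.
\end{prop}

\begin{prop}\label{prop:confine}
Let $g_a(z)=e^{2\pi ia}(z+v(z,a))$, where $v$ is smooth for $|z|\leq2$ and $a$ near $\alpha$, and flat on $\{a=\alpha\}$. Suppose that for each rational $a=p/q$ near $\alpha$ we have $g_a^q=\id$ on every connected open set $W\supset\{|z|<1/2\}$ such that $g_a^j(W)\subset\{|z|<2\}$ for $0\leq j<q$. Then, for all $a$ close enough to $\alpha$, every orbit of $g_a$ that starts in $\{|z|\leq1/2\}$ stays in $\{|z|\leq1\}$.
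\end{prop}

These two propositions imply the theorem. The function $a(E)$ maps a small interval $(0,E_0)$ onto an interval on one side of $\alpha$. The derivatives of its inverse $E(a)$ are bounded by powers of $1/|a-\alpha|$. Given $0<\delta<\delta_0/2$, put $g_a(z)=\delta^{-1}f_{E(a)}(\delta z)$ on that side of $\alpha$, and $g_a(z)=e^{2\pi ia}z$ elsewhere. By \eqref{eq:return} and Proposition \ref{prop:periodic}, this family satisfies the hypotheses of Proposition \ref{prop:confine}.

So on all sufficiently small positive levels, orbits of $f_E$ that start in $|z|\leq\delta/2$ stay in $|z|\leq\delta$. Between two returns $|z|$ changes by less than any power of $E$, and $I_1=O(E+|z|^2)$. As $\delta$ is arbitrary, the origin is stable. \qed

\subsection{Proof of Proposition \ref{prop:periodic}}
Recall that an area-preserving germ with multiplier $\lambda$, where $|\lambda|=1$ and $\lambda^j\neq1$ for $1\le j\leq2k+2$, has Birkhoff invariants $\beta_1,\dots,\beta_k$. They are the coefficients of $I,\dots,I^k$ in the rotation angle of its normal form. In linear symplectic coordinates in which the linear part is a rotation, $\beta_k$ is a polynomial in $\lambda^{\pm1}$ and finitely many Taylor coefficients, divided by a product of factors $\lambda^j-1$. Let $\beta_k(E)$ be the invariants of $f_E$ at $z_E$.

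\begin{lem}\label{lem:vanish}
There is $E_0>0$ such that $\beta_k(E)=0$ for all $k\geq1$ and all $E\in(0,E_0)$ with $a(E)$ irrational.
\end{lem}

\begin{proof}
We return to the original coordinates and use Proposition \ref{prop:DC}(1). The function
\[
H_s(w)=s^{-2}H(sw)=\int_0^1(1-t)D^2H(tsw)(w,w)\,dt
\]
is of class $C\{M\}$ in $(s,w)$, and $H_0=\omega\cdot I$. Consider the return map of $H_s$ to $\{y_1=0,\ x_1>0\}$ in the level $H_s=1$, near $x_2=y_2=0$. It is of class $C\{M\}$ in all variables, including $s$, and at $s=0$ it is an irrational rotation.

On a fixed interval $|s|<s_0$, the fixed point of this map, its multiplier $\lambda(s)$, and a linear change reducing its linear part to a rotation are of class $C\{M\}$ in $s$. So are all its Taylor coefficients at the fixed point. Its $k$-th Birkhoff invariant is thus a quotient $Q_k(s)/D_k(s)$. Here $Q_k$ is of class $C\{M\}$ on the whole interval $(-s_0,s_0)$, and $D_k$ is a product of factors $\lambda(s)^j-1$.

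For small $s>0$ the fixed point corresponds, after rescaling, to the closed orbit of $H$ through $z_{s^2}$. The Birkhoff invariants do not depend on the section, so $Q_k(s)/D_k(s)=s^{2k}\beta_k(s^2)$. By \eqref{eq:return}, this is smaller than any power of $s$ as $s\to0^+$. Hence $Q_k$ is flat at $0$, and by quasi-analyticity it vanishes on $(-s_0,s_0)$.
\end{proof}

The next lemma rests on the fact that resonant terms contribute to the twist with a common sign. A similar positivity rules out isochronous Hamiltonian centres with homogeneous nonlinearity \cite{CD}, and second-order effects of resonant terms cause the divergence of the normal forms in \cite{Fay}.

\begin{lem}\label{lem:poles}
If $E_1>0$ is small and $a(E_1)=p/q$, then $f_{E_1}^q-\id$ is flat at $z_{E_1}$.
\end{lem}

\begin{proof}
Near $E_1$, the map $f_E$ is the period map of a smooth Hamiltonian $K(z,t,E)$ that is $2\pi$-periodic in $t$. We use periodic symplectic changes of $z$ that are smooth in $E$ near $E_1$, and write $z=\sqrt{2I}e^{ix}$. Since $2a(E_1)\notin\Z$, a translation and a Floquet reduction give $K=a(E)I+O(|z|^3)$. We show by induction that $K$ can be reduced to $a(E)I+O(|z|^d)$ for every $d$. This implies the lemma.

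Suppose this holds for some $d\geq3$. The Taylor series of $K$ is then
\[
aI+\sum_{j\geq d}I^{j/2}u_j(x,t,E),\qquad u_d=\sum_{|k|\leq d,\ l\in\Z}u_{kl}(E)e^{i(kx+lt)}.
\]
When $a=a(E)$ is irrational, the normal form $\mathcal N(I)$ is determined by the formal equation $\partial_tS+K(x,I+\partial_xS,t)=\mathcal N(I)$, where $S=\sum_{j\geq d}I^{j/2}\sigma_j(x,t)$. By Lemma \ref{lem:vanish}, $\mathcal N=aI$. At order $I^{d/2}$ we get
\begin{equation}\label{eq:homological}
u_{00}=0,\qquad(\partial_t+a\partial_x)\sigma_d=-u_d.
\end{equation}
At order $I^{d-1}$ the only nonlinear term is $\frac d2u_d\,\partial_x\sigma_d$. Taking the mean $\langle\cdot\rangle$ over $(x,t)$ gives
\[
0=\langle u_{2d-2}\rangle-\frac d2\sum_{k\neq0,\ l}\frac{|u_{kl}(E)|^2}{a(E)+l/k}.
\]

Multiply this by $a(E)-p/q$, and let $E\to E_1$ through values with $a(E)$ irrational. We find that the sum of $|u_{kl}(E_1)|^2$ over all $(k,l)$ with $k\neq0$ and $kp/q+l=0$ is zero. So each of these coefficients vanishes at $E_1$. Since $a'(E_1)\neq0$, the quotients $u_{kl}/(ka+l)$ are smooth near $E_1$. All other divisors with $(k,l)\neq0$ are bounded away from zero, and $u_{00}$ vanishes identically by continuity.

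Thus \eqref{eq:homological} has a solution $\sigma_d$ that is smooth in $E$ near $E_1$, and $I^{d/2}\sigma_d$ is a homogeneous polynomial of degree $d$ in $z,\bar z$. It generates a change of variables that removes the terms of degree $d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:periodic}]
Let $Z$ be the set of points of $W$ at which $f_E^q-\id$ is flat. It is closed in $W$, and it is non-empty by Lemma \ref{lem:poles}. The orbit of $H$ through a point $z\in Z$ closes up after $q$ returns. Near $z$, the map $f_E^q$ is smoothly conjugate to the holonomy along this loop on any transversal in the level. Take a transversal cut out by an affine hyperplane of the original coordinates. The holonomy is then of class $C\{M\}$ and infinitely tangent to the identity, so it is the identity near its fixed point. Hence $Z$ is open, and $Z=W$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:confine}}
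Let $\|\cdot\|_j$ be the $C^j$ norm in $(z,a)$. The sign $\lesssim$ denotes an inequality up to an absolute constant. Let $N_0$ be a large integer and $N_{n+1}=\lfloor N_n^{3/2}\rfloor$. Put $\Omega_n=\{|z|\leq r_n,\ |a-\alpha|\leq\eta_n\}$, where
\[
r_0=\tfrac32,\qquad\eta_0=N_0^{-1/2},\qquad r_{n+1}=r_n-\frac2{N_n},\qquad\eta_{n+1}=\eta_n-\frac{61}{N_n}.
\]
For large $N_0$ we have $r_n\geq1$ and $\eta_n\geq\eta_0/2$.

We construct smooth functions $v_n$ on $\C\times\R$, supported in the box $\{|z|\leq2,\ |a-\alpha|\leq1\}$, and diffeomorphisms $\Psi_n$ of $\C$ depending on $a$. Writing $g_n=e^{2\pi ia}(z+v_n)$ and omitting the parameter from $g=g_a$, we require
\begin{gather}
\|v_n\|_0\leq N_n^{-8},\qquad\|v_n\|_{60}\leq N_n^{45},\label{eq:ind1}\\
|\Psi_n-\id|\leq\sum_{j<n}N_j^{-5},\qquad g\circ\Psi_n=\Psi_n\circ g_n\ \text{ on }\Omega_n.\label{eq:ind2}
\end{gather}
This is enough. Indeed, if $|z|\leq1/2$ and $|a-\alpha|\leq\eta_0/2$, these conditions give $|g^j(z)|\leq1$ for $j\leq N_n$, and $n$ is arbitrary.

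To start, take $\Psi_0=\id$, and let $v_0$ be $v$ multiplied by a cut-off equal to $1$ on $\Omega_0$ and supported in $\{|z|\le2,\ |a-\alpha|\leq2\eta_0\}$. Then \eqref{eq:ind1} holds for large $N_0$ because $v$ is flat on $\{a=\alpha\}$.

Now assume \eqref{eq:ind1} and \eqref{eq:ind2} at step $n$, and write $N=N_n$, $\varphi=v_n$. Interpolation gives $\|\varphi\|_1\lesssim N^{-7}$. Decompose $\varphi=\sum_{k\in\Z}\varphi_k$, where
\[
\varphi_k(z,a)=\int_0^1e^{-2\pi i(k+1)t}\varphi(e^{2\pi it}z,a)\,dt.
\]
The operator $\mathcal Lu=e^{-2\pi ia}u(e^{2\pi ia}z,a)-u(z,a)$ multiplies the $k$-th component of $u$ by $e^{2\pi ika}-1$. Let
\[
\Omega'=\{|z|\leq r_n-1/N,\ |a-\alpha|\leq\eta_n-60/N\}.
\]

\smallskip
\emph{Step 1: the resonant components are small.}
Let $a=p/q$, not necessarily in lowest terms, with $1\le q\leq N$ and $|a-\alpha|\leq\eta_n$. Under $g_n$ the disc $D=\{|z|<r_n-1/N\}$ stays in $\{|z|\leq r_n\}$ for $q$ iterates. The hypothesis of the proposition applies to $W=\Psi_n(D)$, so $g_n^q=\id$ on $D$.

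For $z\in D$ put $z_j=e^{-2\pi ija}g_n^j(z)$. Then
\[
z_{j+1}-z_j=e^{-2\pi ija}\varphi(e^{2\pi ija}z_j,a),\qquad z_q=z,\qquad|z_j-z|\leq q\|\varphi\|_0.
\]
Summing over $j$ gives
\[
\Big|\frac1q\sum_{j=0}^{q-1}e^{-2\pi ija}\varphi(e^{2\pi ija}z,a)\Big|\lesssim q\|\varphi\|_0\|\varphi\|_1\lesssim N^{-14}.
\]
The average on the left is the sum of the $\varphi_k$ with $ka\in\Z$. Projecting on one component, we obtain
\begin{equation}\label{eq:res}
|\varphi_k(z,p/q)|\lesssim N^{-14}\qquad\text{if }z\in\overline D\text{ and }kp/q\in\Z.
\end{equation}
For $k=0$ this applies at all the nodes $p/N$ in $[\alpha-\eta_n,\alpha+\eta_n]$. Lagrange interpolation at $60$ consecutive nodes then gives
\begin{equation}\label{eq:mean}
|\varphi_0|\lesssim N^{-14}+N^{-60}\|\varphi\|_{60}\lesssim N^{-14}\qquad\text{on }\Omega'.
\end{equation}

\smallskip
\emph{Step 2: the linearized equation.}
Let $\psi$ be the convolution of $\varphi$ with a compactly supported mollifier at scale $1/N$ whose moments of orders $1$ to $59$ vanish. Then
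\[
\|\psi\|_j\lesssim N^{j-8}\quad(j\le61),\qquad\|\psi\|_{60}\lesssim N^{45},\qquad\|\varphi-\psi\|_0\lesssim N^{-15}.
\]
Fix a smooth $\chi$ supported in $(-\frac12,\frac12)$ with $\chi(0)=1$. For $0<|k|\leq N$ define
\[
w_k(z,a)=\sum_{p\in\Z}\psi_k(z,p/k)\,\chi\big(N(a-p/k)\big),\qquad u=\sum_{0<|k|\leq N}\frac{\psi_k-w_k}{e^{2\pi ika}-1}.
\]
Each numerator has $C^j$ norm $\lesssim N^{j-8}$ and vanishes at the zeros $p/k$ of the denominator, which are simple. Dividing by $a-p/k$ costs one derivative. For $|ka-p|\le3/4$, the remaining factor $(a-p/k)/(e^{2\pi ika}-1)$ has $C^j$ norm $\lesssim N^j$. Summing over $k$ gives
\[
\|u\|_j\lesssim N^{j-6}\qquad(j\leq60).
\]
Moreover,
\[
\varphi-\mathcal Lu=(\varphi-\psi)+\psi_0+\sum_{|k|>N}\psi_k+\sum_{0<|k|\leq N}w_k.
\]
We have $|\psi_k|\lesssim|k|^{-60}N^{45}$ for $k\ne0$. On $\Omega'$, \eqref{eq:res} and \eqref{eq:mean} bound each $w_k$, and $\psi_0$, by a constant times $N^{-14}$. Hence $|\varphi-\mathcal Lu|\lesssim N^{-13}$ on $\Omega'$.

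\smallskip
\emph{Step 3: the new map.}
Since $\|u\|_1\lesssim N^{-5}$, the map $\Theta=\id+u$ is a diffeomorphism of $\C$ for each $a$. Write $\Theta^{-1}\circ g_n\circ\Theta=e^{2\pi ia}(z+\varphi')$. Then
\[
\varphi'=\varphi-\mathcal Lu+\big[\varphi(z+u)-\varphi(z)\big]-e^{-2\pi ia}\big[u(e^{2\pi ia}(z+\varphi'))-u(e^{2\pi ia}z)\big].
\]
The first bracket is $\lesssim\|\varphi\|_1\|u\|_0\lesssim N^{-13}$, and the second is at most $|\varphi'|/2$. So $|\varphi'|\lesssim N^{-13}$ on $\Omega'$.

The tame estimates for composition and inversion of maps with bounded $C^1$ norms \cite{Ham} give, on the box,
\[
\|\varphi'\|_{60}\lesssim1+\|\varphi\|_{60}+\|u\|_{60}\lesssim N^{54}.
\]
By interpolation, $\|\varphi'\|_j\lesssim N^j$ there for $j\leq60$. Let $v_{n+1}$ be $\varphi'$ multiplied by a cut-off that equals $1$ on $\Omega_{n+1}$, is supported in $\Omega'$, and has $C^j$ norms $\lesssim N^j$. Then
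\[
\|v_{n+1}\|_0\lesssim N^{-13},\qquad\|v_{n+1}\|_{60}\lesssim N^{60}.
\]
As $N_{n+1}=\lfloor N^{3/2}\rfloor$ and $N_0$ is large, \eqref{eq:ind1} holds at step $n+1$. Finally $\Psi_{n+1}=\Psi_n\circ\Theta$ satisfies \eqref{eq:ind2}. \qed

\section{Appendix: Results from KAM theory and on Denjoy--Carleman classes}

The first result is Herman's conditional conjugacy theorem for smooth Hamiltonians, proved in \cite{Fej}. We state it for finite-dimensional families of Lagrangian tori. It requires no non-degeneracy.

\begin{thm}\label{thm:herman}
Let $H_c$, for $c$ near $0\in\R^2$, be a smooth family of smooth Hamiltonians defined near $\T_0$. Assume $H_0=\omega\cdot R+O(|R|^2)$ with $\omega\in\mathcal D_{\gamma,\tau}$. For small $c$ there are $\xi(c)\in\R^2$, $S_c\in C^\infty(\T^2)$ and $\phi_c\in\mathrm{Diff}^\infty(\T^2)$, depending smoothly on $c$ and equal to $\omega$, $0$ and $\id$ at $c=0$, with the following property. Whenever $\xi(c)\in\mathcal D_{\gamma,\tau}$, the graph of $dS_c$ is invariant under the flow of $H_c$, and $\phi_c$ conjugates the flow on it to the linear flow with frequency $\xi(c)$.
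\end{thm}

The second is Moser's twist theorem \cite{Mo1}.

\begin{thm}\label{thm:moser}
Let $W$ be a smooth function with $W'\neq0$ on a compact interval $Y$. There are $\ell\in\mathbb N$ and $\epsilon>0$ such that the following holds for every $\beta\in\R$. Any smooth exact symplectic embedding $\T\times Y\to\T\times\R$ that is $\epsilon$-close in $C^\ell$ to $(x,y)\mapsto(x+\beta+W(y),y)$ has an invariant graph on which it is conjugate to an irrational rotation.
\end{thm}

For part (1) of the last statement see \cite{BM,Ko1,Ko2}. For parts (2) and (3) see \cite[Sections 1.3 and 1.4]{Hor}.

\begin{prop}\label{prop:DC}
Let $M$ be admissible.
\begin{enumerate}
\item The class $C\{M\}$ contains the analytic functions and is closed under products, composition and differentiation. The implicit function theorem holds in it. Flows of $C\{M\}$ vector fields are of class $C\{M\}$, jointly in time, initial condition and parameters.
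\item If $C\{M\}$ is quasi-analytic, a function of this class on a connected open set that is flat at one point vanishes identically.
\item If $C\{M\}$ is not quasi-analytic, then $(M_n/n!)^{1/n}\to\infty$. For every compact subset $K$ of an open set $U$ and every $\rho>0$, there is $\chi\in C_c^\infty(U)$, equal to $1$ near $K$, with $\sup_\beta\|\partial^\beta\chi\|_\infty/(\rho^{|\beta|}M_{|\beta|})<\infty$.
\end{enumerate}
\end{prop}

\begin{thebibliography}{99}

\bibitem{Arn} V. I. Arnold, \emph{The stability of the equilibrium position of a Hamiltonian system of ordinary differential equations in the general elliptic case}, Soviet Math. Dokl. \textbf{2} (1961).

\bibitem{BM} E. Bierstone and P. D. Milman, \emph{Resolution of singularities in Denjoy--Carleman classes}, Selecta Math. \textbf{10} (2004).

\bibitem{Bou} A. Bounemoura, \emph{Non-degenerate Liouville tori are KAM stable}, Adv. Math. \textbf{292} (2016).

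\bibitem{CM} H. E. Cabral and K. R. Meyer, \emph{Stability of equilibria and fixed points of conservative systems}, Nonlinearity \textbf{12} (1999).

\bibitem{CD} C. J. Christopher and J. Devlin, \emph{Isochronous centers in planar polynomial systems}, SIAM J. Math. Anal. \textbf{28} (1997).

\bibitem{EFK1} L. H. Eliasson, B. Fayad and R. Krikorian, \emph{KAM-tori near an analytic elliptic fixed point}, Regul. Chaotic Dyn. \textbf{18} (2013).

\bibitem{EFK2} L. H. Eliasson, B. Fayad and R. Krikorian, \emph{Around the stability of KAM tori}, Duke Math. J. \textbf{164} (2015).

\bibitem{FF} G. Farr\'e and B. Fayad, \emph{Instabilities for analytic quasi-periodic invariant tori}, arXiv:1912.01575.

\bibitem{Fay} B. Fayad, \emph{Lyapunov unstable elliptic equilibria}, J. Amer. Math. Soc. \textbf{36} (2023).

\bibitem{FK1} B. Fayad and R. Krikorian, \emph{Herman's last geometric theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

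\bibitem{FK2} B. Fayad and R. Krikorian, \emph{Some questions around quasi-periodic dynamics}, Proceedings of the ICM 2018; arXiv:1809.10375.

\bibitem{FPSS} B. Fayad, J. Paradela, M. Saprykina and T. M. Seara, \emph{On the density of Lyapunov unstable elliptic equilibria}, arXiv:2609.03722.

\bibitem{Fej} J. F\'ejoz, \emph{D\'emonstration du `th\'eor\`eme d'Arnold' sur la stabilit\'e du syst\`eme plan\'etaire (d'apr\`es Herman)}, Ergodic Theory Dynam. Systems \textbf{24} (2004).

\bibitem{Ham} R. S. Hamilton, \emph{The inverse function theorem of Nash and Moser}, Bull. Amer. Math. Soc. \textbf{7} (1982).

\bibitem{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{Ko1} H. Komatsu, \emph{The implicit function theorem for ultradifferentiable mappings}, Proc. Japan Acad. Ser. A \textbf{55} (1979).

\bibitem{Ko2} H. Komatsu, \emph{Ultradifferentiability of solutions of ordinary differential equations}, Proc. Japan Acad. Ser. A \textbf{56} (1980).

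\bibitem{Mo1} J. Moser, \emph{On invariant curves of area-preserving mappings of an annulus}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1962).

\bibitem{Mo2} J. Moser, \emph{On commuting circle mappings and simultaneous Diophantine approximations}, Math. Z. \textbf{205} (1990).

\bibitem{Rus} H. R\"ussmann, \emph{\"Uber die Normalform analytischer Hamiltonscher Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung}, Math. Ann. \textbf{169} (1967).

\bibitem{Tru} F. Trujillo, \emph{Lyapunov instability in KAM stable Hamiltonians with two degrees of freedom}, arXiv:1912.12851.

\end{thebibliography}

\end{document}
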